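\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tp}{^{\mathrm{t}}}
\begin{document}
\title[Power-law random banded matrices]
{Anderson transition and multifractality of power-law random banded matrices with Cauchy disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider real Gaussian matrices whose entries decay as $|x-y|^{-\alpha}$
beyond a fixed band width $b$, with a Cauchy potential of any positive strength
added on the diagonal. The non-linear sigma model predicts a metal-insulator
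transition at $\alpha=1$ for every $b$, with multifractal states at the
transition. We prove that for every $b$ the spectrum is purely absolutely
continuous for $\frac12<\alpha<1$, purely singular continuous for $\alpha=1$,
and pure point for $\alpha>1$. At $\alpha=1$ the eigenvectors are fractal for
every $b$ and multifractal for large $b$.
\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}

Much of what is believed about the Anderson transition comes from the
non-compact non-linear sigma models of Wegner \cite{weg} and Efetov \cite{efe}.
For time-reversal invariant systems without spin, the first step in their
derivation is the hyperbolic Hubbard-Stratonovich transformation, whose
$\mathrm{O}_{p,q}$-invariant form was made rigorous by Fyodorov, Wei and
Zirnbauer \cite{fwz}. The later steps are a saddle-point approximation and a
renormalization group analysis. These lead to the most characteristic prediction
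of the theory \cite{weg2}: at the transition point the wave functions are neither
localized nor uniformly extended, but \emph{multifractal}.

The standard testing ground for this prediction is the power-law random banded
matrix of Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{mfdqs}. It
describes a chain with random hopping amplitudes of size $|x-y|^{-\alpha}$ beyond
a band width $b$. That such amplitudes are marginal when $\alpha$ equals the
dimension was noticed by Anderson \cite{and} and analysed by Levitov \cite{lev}.
The sigma model of \cite{mfdqs} predicts extended states for $\alpha<1$ and
localized states for $\alpha>1$, whatever the value of $b$. At $\alpha=1$ it
predicts a line of critical points, with fractal dimensions
$D_q\simeq 1-\mathrm{const}\cdot q/b$ for large $b$. The review \cite{em}
describes the extensive numerical evidence.

Rigorous results have so far stayed away from the critical point. For $\alpha>1$,
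localization is known at strong disorder \cite{am,js}, and at any disorder when
the decay is much faster \cite{jm}. Fan, Yang and Yin \cite{fyy} bound the
localization length from below; for summable variance profiles their complete
delocalization result needs a band width growing with the size of the matrix.
For the hierarchical analogue introduced in \cite{for}, von Soosten and Warzel
\cite{sw1,sw2} treat the localized side and part of the delocalized side. The
recent work \cite{oai1,oai2} on the short-range Anderson model establishes
absolutely continuous spectrum at weak disorder in dimension $d\ge3$ and pure
point spectrum in dimension two. It does not concern a transition point.

\subsection{Statement of result}

Fix $\alpha>\frac12$, $b>0$ and $\lambda>0$. On $\mathbb{Z}$, or on the ring
$\mathbb{Z}/L\mathbb{Z}$ with its periodic distance, let
\begin{equation}\label{eq:model}
 H=H^0+V,\qquad \E\,(H^0_{xy})^2=(1+\delta_{xy})\,s(|x-y|),\qquad
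 s(\ell)=\frac{b^{2\alpha-1}}{(b+\ell)^{2\alpha}}\;.
\end{equation}
Here $H^0$ is real symmetric with independent centered Gaussian entries. The
matrix $V$ is diagonal and independent of $H^0$, with independent entries of
Cauchy density $\lambda/\pi(v^2+\lambda^2)$.

\begin{thm}\label{thm:1}
For all $b,\lambda>0$, the spectrum of $H$ on $\ell^2(\mathbb{Z})$ is almost surely
\begin{itemize}
\item purely absolutely continuous if $\frac12<\alpha<1$,
\item purely singular continuous if $\alpha=1$,
\item pure point if $\alpha>1$.
\end{itemize}
\end{thm}

On the ring, let $E_n$ and $\varphi_n$ be the eigenvalues and normalized real
eigenvectors. For an energy interval $J$ write
$\langle X_n\rangle_J=\E\sum_{E_n\in J}X_n\,/\,\E\,\#\{n:E_n\in J\}$, and define
the fractal dimensions
\[
 D_q(J)=\frac{\log\big\langle\sum_x|\varphi_n(x)|^{2q}\big\rangle_J}{(1-q)\log L},
 \qquad
 D_1(J)=\frac{\big\langle-\sum_x\varphi_n(x)^2\log\varphi_n(x)^2\big\rangle_J}{\log L}\;.
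\]
For $q\ge1$, localized states give $D_q\to0$ and uniformly extended states give
$D_q\to1$. States spread evenly over $L^D$ sites give $D_q\to D$ for all $q\geq 1$.

\begin{thm}\label{thm:2}
Let $\alpha=1$ and $b,\lambda>0$. Given $H$, draw a pair $(n,x)$ with probability
$\varphi_n(x)^2/L$. For every $\varepsilon>0$ there is $c>0$ such that, for all large $L$,
\[
 \P\big(L^{-1+c}\le\varphi_n(x)^2\le L^{-c}\big)\ge1-\varepsilon .
\]
Moreover $\limsup_L D_1(\mathbb{R})\le C(\lambda)\,b^{1/6}$ for $b\le1$.
\end{thm}

\begin{thm}\label{thm:3}
Let $\alpha=1$ and fix $\lambda,E_0>0$. There are $c,C,b_0>0$ such that for all
$b\ge b_0$, all intervals $J\subset[-E_0,E_0]$ of positive length, and
$1<q\le b^{1/3}$,
\[
 \liminf_{L\to\infty}D_1(J)\ge1-\frac{C}{b}\;,\qquad
 \limsup_{L\to\infty}D_q(J)\le1-\frac{c\,q}{b}\;.
\]
\end{thm}

\begin{cor}
For large fixed $b$ the critical eigenvectors are multifractal: on every such
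interval $J$, one has $\limsup D_q(J)<\liminf D_1(J)$ for $C/c<q\le b^{1/3}$.
\end{cor}

\begin{rem}
All parameters are held fixed as $L\to\infty$. Since $J$ may be arbitrarily short,
the corollary is not an artefact of mixing different energies. The information
dimension is close to $0$ for small $b$ and close to $1$ for large $b$, so the
critical behavior does vary along the line $\alpha=1$.

The Cauchy term may be arbitrarily weak, but our proofs need it. The purely
Gaussian case $\lambda=0$ remains open. We also do not prove that the $D_q$
converge, determine the coefficient of $q/b$, or bound $D_q$ from below for $q>1$.
\end{rem}

\begin{rem}
The proofs do not use the integral representation of \cite{fwz}. They rest on an
operator form of Minami's estimate \cite{min}, which bounds conductances from
above, and on the fact that $H^0$ supplies independent couplings at every length
scale. Several tools are borrowed. The exact Cauchy average is Lloyd's \cite{llo}.
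Its Brownian interpolation is used by Sabot \cite{sab}. The quantities
$|G_{xy}|^2$ are treated as conductances in \cite{oai1,sab}. Sect.~\ref{sect:ac}
uses the method of characteristics, as in \cite{sw1,sw2}. Measuring dimension
along a martingale follows Makarov \cite{mak}, and the logarithmic test function
of Sect.~\ref{sect:multi} is that of McBryan and Spencer \cite{ms}.
\end{rem}

In Sect.~\ref{sect:background} we reduce the question of spectral type to the
study of one number $\gamma\in[0,1]$ at each energy scale. The basic estimates
are collected in Sect.~\ref{sect:basics}. The cases $\alpha>1$ and $\alpha<1$ are
treated in Sects.~\ref{sect:pp} and \ref{sect:ac}. The critical case is the
subject of Sects.~\ref{sect:crit} and \ref{sect:multi}.

\section{Background}\label{sect:background}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_2$ for the
operator and Hilbert-Schmidt norms, and
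$|u\wedge w|^2=|u|^2|w|^2-|\langle u,w\rangle|^2$. We will use the
non-commutative Khintchine inequality \cite{lp} in the following form. If $B$ is
antisymmetric with independent centered Gaussian entries, then
\begin{equation}\label{eq:khin}
 \E\,\Tr(B\tp B)^j\le C_j\sum\nolimits_x\Big(\sum\nolimits_y\E B_{xy}^2\Big)^j .
\end{equation}

On $\mathbb{Z}$, the operator $H$ is almost surely essentially self-adjoint on
finitely supported vectors. To see this, let $f$ be a trapezoidal cutoff of width
$R$ and $B=[H^0,f]$. The row sums of the variances of $B$ are
$O(R^{-\min(2\alpha-1,1)})$ and their total is $O(R)$. By \eqref{eq:khin} with $j$
large, $\|B\|\to0$ along a subsequence. But $H^\ast u=\pm\ii u$ implies
$|fu|\le\|B\|\,|u|$, so $u=0$.

It follows that the ring converges to $\mathbb{Z}$ in law, in the strong resolvent
sense. We therefore prove all estimates on the ring, uniformly in $L$.

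For $z=E+\ii\eta$ with $\eta>0$, let $G=(H-z)^{-1}$ and
$\rho=\Im G=\eta\,G\bar G$. For a site $x$ put
\[
 \psi=G\delta_x,\qquad v=\psi/|\psi|,\qquad F=G_{xx},\qquad Y=\Im F=\eta|\psi|^2 .
\]
Our main object is the phase rigidity \cite{vlbb} of the wave $\psi$,
\begin{equation}\label{eq:gamma}
 \gamma=|v\tp v|=\eta\,|F'(z)|/Y,\qquad 1-\gamma^2=|v\wedge\bar v|^2 .
\end{equation}
It is the length of the gradient of $\log Y$ in the hyperbolic metric of the upper
half plane. In particular $\log Y$ is $1$-Lipschitz in that metric.

Given $H$, draw $E_\ast$ from the spectral measure $\mu_x$ of $\delta_x$. Put
$E=E_\ast+\eta\xi$, with $\xi$ standard Cauchy. Call the resulting law $\Q_\eta$.
Under it, $(H,E)$ has density $\pi^{-1}Y(E+\ii\eta)$ with respect to $d\P\,dE$.

Next let $z_\tau$ be hyperbolic Brownian motion, with generator
$\frac12\eta^2\Delta$, started at $E_\ast+\xi+\ii$ and conditioned to converge to
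$E_\ast$. This is the Doob transform by the Poisson kernel at $E_\ast$.
Unconditioned motion preserves Lebesgue measure in the horizontal direction, so
\[
 z_\tau=E_\ast+\eta_\tau(\xi_\tau+\ii).
\]
Here $\xi_\tau$ is standard Cauchy, $\log\eta_\tau$ is normal with mean $-\tau/2$
and variance $\tau$, and the two are independent of each other and of
$(H,E_\ast)$. Thus \emph{given $\eta_\tau=\eta$ we see the law $\Q_\eta$}.

After averaging over $E_\ast$, the process is the Doob transform by $Y$. Hence
\begin{equation}\label{eq:ito}
 \log Y(z_\tau)=\log Y(z_0)+\int_0^\tau\gamma(z_u)\,d\beta_u
 +\tfrac12\int_0^\tau\gamma(z_u)^2\,du
\end{equation}
with a standard Brownian motion $\beta$. Jensen's inequality gives
$1\ge Y(E+\ii)\ge(1+|(H-E)\delta_x|^2)^{-1}$, so $\E|\log Y(z_0)|$ is bounded.
Using the Lipschitz property we obtain
\begin{equation}\label{eq:key}
 \log Y(E_\ast+\ii\,\mathrm{e}^{-\tau/2})
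 =\tfrac12\int_0^\tau\gamma(z_u)^2\,du+O(1+\sqrt\tau)\quad\text{in }L^1 .
\end{equation}

Finally, recall what happens as $\eta\to0$, for $\mu_x$-almost every $E_\ast$. The
quantity $Y(E_\ast+\ii\eta)$ has a finite positive limit on the absolutely
continuous part of $\mu_x$ and tends to infinity on the singular part. Also
$\eta\,Y(E_\ast+\ii\eta)\to\mu_x(\{E_\ast\})$.

\section{Basics from the Cauchy average}\label{sect:basics}

A \emph{reduced model} is a matrix of the form \eqref{eq:model} in which some
Gaussian variances have been lowered. Its \emph{deficit} is the largest row sum of
the removed variances. The estimates of this section hold for all reduced models.
Constants may depend on $\alpha$, $\lambda$ and on a bound $E_0$ for the energy.
A dependence on $b$ is allowed unless $b\ge1$ or the contrary is stated.

Let $G_0=(H^0-z-\ii\lambda)^{-1}$ and $\rho_0=\Im G_0$. Then
$0\le\rho_0\le1/\lambda$ and $\int\rho_0\,dE=\pi\,\mathrm{Id}$.

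\begin{lem}\label{lem:minami}
Averaging over $V$ gives $\E_V\,G=G_0$ and $\E_V\,G\otimes G=G_0\otimes G_0$. For
every real antisymmetric $B$ not depending on $V$,
\begin{equation}\label{eq:minami}
 \E_V\,\Tr\rho B\rho B\tp\le\Tr\rho_0B\rho_0B\tp .
\end{equation}
\end{lem}

\begin{proof}
The matrix $G$ is bounded and holomorphic in each $V_y$ in the lower half plane.
The Cauchy law is the harmonic measure seen from $-\ii\lambda$. This gives the two
identities.

For \eqref{eq:minami} we replace the $V_y$ by $-\ii\lambda$ one at a time. Let $G'$
be the value of $G$ at $V_y=-\ii\lambda$ and let $u=G'\delta_y$. Then
$G=G'+\zeta\,uu\tp$, where $\zeta$ has mean zero in $V_y$. So $\rho=\Im G'+X$ with
$X=\Im(\zeta\,uu\tp)$ centered. Since $u\tp Bu=0$, expanding gives
\begin{equation}\label{eq:neg}
 \Tr XBXB\tp=-2\,|\zeta|^2\,j(u)^2\le0,\qquad j(u):=(\Re u)\tp B\,(\Im u).
\end{equation}
The terms linear in $X$ average to zero.
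\end{proof}

Let $I$ be an interval of sites and $\Pi$ the projector onto it. Put
$m_I=|I|^{-1}\Tr\Pi G$. Summing \eqref{eq:minami} over
$B=\delta_x\delta_y\tp-\delta_y\delta_x\tp$ with $x,y\in I$ gives
\begin{equation}\label{eq:two}
 \E_V\big[(\Tr\Pi\rho)^2-\Tr(\Pi\rho\Pi)^2\big]\le(\Tr\Pi\rho_0)^2 .
\end{equation}
As $\rho\le1/\eta$, the $V$-variance of $\Tr\Pi\rho$ is at most
$\eta^{-1}\Tr\Pi\rho_0$.

For the unreduced model define $\bar m(E)=\E\,(H^0-E-\ii\lambda)^{-1}_{xx}$. By
Jensen's inequality, $\Im\bar m(E)\ge c>0$ for $|E|\le E_0$.

\begin{lem}\label{lem:dos}
If the deficit and $|z-E|$ are at most $t$, and $\eta=\Im z\le1$, then
\[
 \E\,|m_I(z)-\bar m(E)|^2\le C\big((|I|\eta)^{-1}+t^2\big).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:minami}, $(\Tr\Pi(G-G_0))^2$ has $V$-mean zero. So the real and
imaginary parts of $m_I$ have the same $V$-variance, which is at most
$1/(\lambda|I|\eta)$. The Gaussian Poincar\'e inequality bounds the variance of
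$|I|^{-1}\Tr\Pi G_0$ by $C|I|^{-2}\,\E\|G_0\Pi G_0\|_2^2\le C/|I|$.

It remains to compare the means. The entry $(G_0)_{xx}$ is Lipschitz in $z$.
Restoring the removed variances $\Delta s$ changes its mean at the rate
\[
 \sum\nolimits_{y,y'}\Delta s_{yy'}\,
 \E\big[(G_0)_{xy}^2(G_0)_{y'y'}+(G_0)_{xy}(G_0)_{yy'}(G_0)_{y'x}\big]=O(t).\qedhere
\]
\end{proof}

Now let $|I|=r\ge3$, and let $I^\circ$ be the middle third of $I$. Let $f$ be the
trapezoid equal to $1$ on $I^\circ$ and $0$ off $I$, and put
\[
 \mathcal{E}_r=\sum\nolimits_{x,y}s(|x-y|)(f_x-f_y)^2 .
\]
For $\alpha=1$ we have $\mathcal{E}_r\le Cb$, with $C$ independent of $b$. For
$\alpha>1$ we have $\mathcal{E}_r\le Cr^{-a}$ for some $a>0$.

Write $g=\eta G$, so that $\|g\|\le1$ and $\Im g=g\bar g$. Whenever $I$ is given,
the site $x$ in $\Q_\eta$ is drawn uniformly from $I^\circ$. For the unreduced
model this makes no difference, by translation invariance.

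\begin{lem}\label{lem:conf}
With constants depending only on $\lambda$, and $\Pi^\perp=\mathrm{Id}-\Pi$,
\[
 \E_{\Q_\eta}\big[|\Pi^\perp v|^2+|\Pi^\perp gv|^2\big]\le\frac{C\,\mathcal{E}_r}{r\eta}\;,
 \qquad \Q_\eta\big(|gv|^2\le u\big)\le C\sqrt u .
\]
\end{lem}

\begin{proof}
With $B=[H^0,f]$ we have $[f,G]=GBG$, so $\|[f,g]\|_2^2=\Tr\rho B\rho B\tp$.
Lemma~\ref{lem:minami} gives $\int\E\|[f,g]\|_2^2\,dE\le\pi\mathcal{E}_r/\lambda$.
For $j=1,2$,
\[
 \sum\nolimits_{x\in I^\circ}|\Pi^\perp g^j\delta_x|^2\le\|[f,g^j]\|_2^2
 \le j^2\|[f,g]\|_2^2 .
\]
Since $Y=|g\delta_x|^2/\eta$, the first claim follows.

For the second, $|gv|^2$ is the conditional mean of
$\eta^2|E_\ast-z|^{-2}=(1+\xi^2)^{-1}$ given $(H,x,E)$. Hence
$\Q_\eta(|gv|^2\le u)\le2\,\P((1+\xi^2)^{-1}\le2u)$.
\end{proof}

\section{The case of $\alpha>1$}\label{sect:pp}

The idea is that a wave confined to a region with fewer than one resonant level is
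a single real eigenvector, up to a phase.

\begin{lem}\label{lem:one}
For $3\le r\le L$, with $C$ depending only on $\lambda$,
\[
 \E_{\Q_\eta}(1-\gamma^2)\le C\varepsilon^{1/3},\qquad
 \varepsilon:=r\eta+\mathcal{E}_r/(r\eta).
\]
\end{lem}

\begin{proof}
Let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues of $\Pi\rho\Pi$. Let $e$ be a
real unit eigenvector for $\sigma_1$, and $P=\Pi-ee\tp$. By \eqref{eq:gamma},
\[
 1-\gamma^2\le4\,\mathrm{dist}(v,\mathbb{C}e)^2=4|\Pi^\perp v|^2+4|Pv|^2 .
\]
The first term has mean $O(\varepsilon)$ by Lemma~\ref{lem:conf}. For the second,
\[
 \sum_{x\in I^\circ}Y\,|Pv|^2\le\Tr P\rho=\sum_{j\ge2}\sigma_j
 \le\sigma_1^{-1}\big[(\Tr\Pi\rho)^2-\Tr(\Pi\rho\Pi)^2\big].
\]
By \eqref{eq:two}, the mean of the bracket integrates over $E$ to at most
$\pi r^2/\lambda$. So the event $\eta\sigma_1\ge u$ contributes at most $Cr\eta/u$.

Finally, $\eta\sigma_1=\|\Pi g\|^2\ge|\Pi gv|^2$. Lemma~\ref{lem:conf} therefore
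gives $\Q_\eta(\eta\sigma_1<u)\le C(\sqrt u+\varepsilon/u)$. Take
$u=\varepsilon^{2/3}$.
\end{proof}

For $\alpha>1$ choose $r$ of order $\eta^{-1/(1+a/2)}$. This gives
$\E_{\Q_\eta}(1-\gamma^2)\le C\eta^c$, and the bound passes to $\mathbb{Z}$. By
\eqref{eq:ito},
\[
 \E\log\big(\eta_\tau Y(z_\tau)\big)
 =\E\log Y(z_0)-\tfrac12\int_0^\tau\E\big(1-\gamma(z_u)^2\big)\,du
\]
is bounded below, uniformly in $\tau$. Now $\eta Y\le1$ always. If $E_\ast$ is not
an atom, then $\eta_\tau Y(z_\tau)\to0$ in probability. Hence $E_\ast$ is almost
surely an atom of $\mu_x$. This proves the third case of Thm.~\ref{thm:1}.

\section{The case of $\alpha<1$}\label{sect:ac}

Here we split off Gaussian couplings that broaden the levels by much more than
$\eta$. A GOE block of variance $\sigma$ means a real symmetric Gaussian matrix
with variances $(1+\delta_{yy'})\sigma$. For a reduced model $A$ put
\[
 \mathfrak{d}_A(z)=L^{-1}\sum\nolimits_x\E\,[\,Y\gamma^2\,].
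\]

\begin{lem}\label{lem:smooth}
Cut the ring into intervals $I$ with $r\le|I|\le2r$. Let $A$ and $A+W$ be reduced
models, where $W$ is independent of $A$ and consists of independent GOE blocks of
variance $t/|I|$. Let $|E|\le E_0$, $\bar m=\bar m(E)$ and $\eta=\Im z\le t$.
Suppose that $t$, $|z-E|$ and the deficit of $A$ are at most $t_\ast\le c$. Then
\[
 \mathfrak{d}_{A+W}(z)\le C\Big(\frac\eta t\Big)^2\mathfrak{d}_A(z+t\bar m)
 +C\Big(\frac t\eta\Big)^2\Big(\frac1{r\eta}+t_\ast^2\Big).
\]
\end{lem}

\begin{proof}
Fix $z'$ with $|z'-z|=\eta/2$. Realize $W$ as a Brownian motion $W_\tau$ at time
$1$, and consider
\[
 G_\tau=\big(A+W_\tau-z'-(1-\tau)t\bar m\big)^{-1},\qquad0\le\tau\le1 .
\]
With $\psi$, $F$, $Y$ and $m_I$ taken from $G_\tau$, It\^o's formula reads
\[
 dF=-\psi\tp dW\,\psi+\sum\nolimits_I\Big(t\,(m_I-\bar m)\,\psi\tp\Pi_I\psi
 +\frac t{|I|}\,\psi\tp\Pi_IG_\tau\Pi_I\psi\Big)d\tau .
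\]
Put $\kappa=t/(r\eta^2)$, $d_I=|m_I-\bar m|$, and
$p_I=Y|\Pi_I\psi|^2/|\psi|^2$. The martingale term has quadratic variation at rate
at most $C\kappa Y^2$. The drift is at most $(2t/\eta)\sum p_Id_I+C\kappa Y$.

Let $\Delta=F_\tau-F_0$, $N=(Y_0^2+|\Delta|^2)^{1/2}$ and $\phi=N-Y_0$. Then
$Y\le2N$ and $\phi\ge|\Delta|^2/2N$. Since $|\Delta|\le N$ and $t\ge\eta$,
\[
 \frac{|\Delta|}N\cdot\frac{2t}\eta\,d_I\le\frac{|\Delta|^2}{N^2}
 +C\Big(\frac t\eta\Big)^2\min(d_I,d_I^2).
\]
The Hessian of $\phi$ as a function of $\Delta$ is at most $1/N$. Therefore
\[
 \frac{d}{d\tau}\E\phi\le C\,\E\phi+C\kappa\,\E Y
 +C\Big(\frac t\eta\Big)^2\E\sum\nolimits_Ip_I\min(d_I,d_I^2).
\]
Now average over $x$. The average of $p_I$ is $(|I|/L)\,\Im m_I$, and
$\Im m_I\le C+d_I$. So the last sum is bounded by $C\sum_I(|I|/L)\,d_I^2$.
Lemma~\ref{lem:dos} and Gronwall's inequality then bound the $x$-average of
$\E\phi$ at $\tau=1$ by the second term in the claim.

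Let $e$ be the mean of $|\Delta|$ at $\tau=1$ over the circle of points $z'$. Let
$Y_A$ and $\gamma_A$ refer to $A$ at the point $z+t\bar m$. Cauchy's formula
gives, for $A+W$ at $z$,
\[
 |Y-Y_A|\le e,\qquad Y\gamma\le C(\eta/t)\,Y_A\gamma_A+2e .
\]
Distinguishing whether or not $e\le Y_A/2$, we get
\[
 Y\gamma^2\le C(\eta/t)^2\,Y_A\gamma_A^2+C\min(e,e^2/Y_A).
\]
On the circle, $Y_0$ is comparable to $Y_A$. The convex function
$u\mapsto(Y_A^2+u^2)^{1/2}-Y_A$ is comparable to $\min(u,u^2/Y_A)$. So by Jensen's
inequality the last term is at most $C$ times the circle mean of $\phi$.
\end{proof}

For $\alpha<1$, take $t=\eta^{1-a}$ and $r=\lceil\eta^{-1-3a}\rceil$. Here $a>0$ is
chosen so small that $(1+3a)(2\alpha-1)<1-a$ and $a<1/5$. For small $\eta$ we then
have $t/r\le s(2r)$, so $H$ has the law of a sum $A+W$ as in the lemma. Since
$\mathfrak{d}_A\le1/\lambda$, we obtain
\[
 \mathfrak{d}_H(E+\ii\eta)\le C\eta^a\qquad(|E|\le E_0,\ \eta\le\eta_0).
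\]
This passes to $\mathbb{Z}$. So the integral of $\gamma(z_u)^2$ over the times at
which $|\Re z_u|\le E_0$ and $\eta_u\le\eta_0$ has finite mean.

Since $z_u\to E_\ast$ and $E_0$ is arbitrary, $\int_0^\infty\gamma^2\,du<\infty$
almost surely. By \eqref{eq:ito}, $\log Y(z_\tau)$ converges. Hence
$Y(E_\ast+\ii\eta_\tau)$ is tight, and $\mu_x$ has no singular part. This proves the
first case of Thm.~\ref{thm:1}.

\section{The critical case}\label{sect:crit}

From now on $\alpha=1$. We show that $\gamma$ stays away from both $0$ and $1$ on
every scale.

\begin{lem}\label{lem:crit}
For every $\varepsilon>0$ there are $\delta,\eta_0,K>0$ such that, for
$\eta\le\eta_0$ and $L\ge2K/\eta$,
\[
 \Q_\eta(\delta\le\gamma\le1-\delta)\ge1-\varepsilon .
\]
\end{lem}

Take an interval $I$ of length $r=\lceil K/\eta\rceil$. We have
$s(r)\ge c\,\eta^2/K^2$; this is the scale invariance of the critical point. So for
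$t$ small depending on $K$, we may write $H=A+\eta W$. Here $A$ is a reduced model
of deficit at most $\eta$, and $W$ is an independent GOE block on $I$ of variance
$t$. We will show that this single block moves $\gamma$ away from $0$ and $1$.

\subsection{Regular configurations}

Let $g$ and $v$ refer to $A$, and let $\Q'$ be the law $\Q_\eta$ for $A$. Call
$(A,E,x)$ \emph{regular} if
\begin{equation}\label{eq:reg}
 |\Tr\Pi g|\le\Lambda,\qquad\|(\Im g)\Pi\|_2^2\ge2,\qquad
 |\Pi v|\ge\tfrac12,\qquad|\Pi gv|\ge\kappa .
\end{equation}
We claim that $\kappa,K,\Lambda,\eta_0$ can be chosen, independently of $t$, so that
the $\Q'$-probability of regularity is at least $1-\varepsilon/2$.

The last two conditions are covered by Lemma~\ref{lem:conf}, because
$\mathcal{E}_r/(r\eta)\le C/K$. We choose $\kappa$ small and then $K$ large.

For the first two, note that the laws of $E$ under $\Q'$ are tight. So we may assume
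$|E|\le E_0$. The density of $(A,E)$ under $\Q'$ is at most $C\,\Im m_I$, and
$\E|m_I|^2\le C$ by Lemma~\ref{lem:dos}. By the Cauchy-Schwarz inequality it
suffices to show that these two conditions hold with high $\P$-probability at each
fixed $E$.

We have $\Tr\Pi g=r\eta\,m_I$, which settles the first condition for $\Lambda\gg K$.
The identity $(\Im g)^2=\frac12(\Im g-\Re g^2)$ gives
\[
 \|(\Im g)\Pi\|_2^2=\tfrac12\,r\eta\,\big(\Im m_I-\eta\,\Re m_I'\big).
\]
By Lemma~\ref{lem:dos} and Cauchy's formula, the bracket equals
$\Im\bar m(E)+O(K^{-1/2}+\eta)$ in $L^2$. This settles the second condition for $K$
large and $\eta_0$ small.

\subsection{Effect of the block}

Fix a regular configuration. Below, $O(\cdot)$ means bounded in probability as
$t\to0$, uniformly in the configuration. Let $W_\tau$ be a Brownian motion with
$W_t=W$, and let $g_\tau=\eta(A+\eta W_\tau-z)^{-1}$. Then
\[
 dg_\tau=-g_\tau\,dW\,g_\tau
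 +\big((\Tr\Pi g_\tau)\,g_\tau\Pi g_\tau+g_\tau\Pi g_\tau\Pi g_\tau\big)\,d\tau .
\]
Stop the process when $|\Tr\Pi g_\tau|$ reaches $2\Lambda$. Until then
$\|g_\tau\Pi\|_2^2=\Im\Tr\Pi g_\tau\le2\Lambda$. So the drift and the quadratic
variation rate of $\Tr\Pi g_\tau$ are bounded, and stopping occurs before time $t$
with probability $O(t)$.

For any fixed vector or matrix $y$, the same bounds give
$\E\|g_\tau y-gy\|_2^2\le Ct\,\|gy\|_2^2$ for the stopped process. Apply this to
$y=\Pi$ and $y=\delta_x$, and freeze the coefficients in the stochastic integral.
The result is
\begin{equation}\label{eq:pert}
 v_t:=g_t\delta_x/|g\delta_x|=v-gWv+O(t),\qquad gWv=O(\sqrt t).
\end{equation}

We will use a small-ball bound. Let $N$ be a centered Gaussian vector with
$\E|N|^2=\sigma^2$, and let $w$ be any fixed vector. Then
$\E\exp(-|w+N|^2/2u^2\sigma^2)\le u$, and hence
\begin{equation}\label{eq:ball}
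 \P(|w+N|\le u\sigma)\le2u .
\end{equation}

\emph{Distance from $0$.} By \eqref{eq:pert},
$v_t\tp v_t=v\tp v-2(gv)\tp Wv+O(t)$. The Gaussian term has variance at least
$4t\,|\Pi gv|^2|\Pi v|^2\ge t\kappa^2$. By \eqref{eq:ball},
$|v_t\tp v_t|\ge t^{3/4}$ with probability tending to one.

\emph{Distance from $1$.} If $|v\wedge\bar v|\ge t^{1/4}$, then
$|v_t\wedge\bar v_t|\ge t^{1/4}/2$ with probability tending to one. Otherwise,
after multiplication by a phase, $v=e+O(t^{1/4})$ with $e$ a real unit vector and
$|\Pi e|\ge1/3$. Then \eqref{eq:pert} gives
\[
 v_t\wedge\bar v_t=v\wedge\bar v-2\ii\,\big((\Im g)We\big)\wedge e+O(t^{3/4}).
\]
The covariance of $We$ is at least $t|\Pi e|^2\Pi$. Since $\|\Im g\|\le1$,
\[
 \E\,\big|\big((\Im g)We\big)\wedge e\big|^2
 \ge t\,|\Pi e|^2\,\big(\|(\Im g)\Pi\|_2^2-1\big)\ge t/9 .
\]
So in both cases $|v_t\wedge\bar v_t|\ge t^{2/3}$ with probability tending to one.

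The density of $\Q_\eta$ with respect to $\Q'\otimes\P_W$ is $|v_t|^2$, which tends
to one in probability. Fixing $t$ small proves Lemma~\ref{lem:crit}.

\subsection{Spectral type and eigenvectors}

On $\mathbb{Z}$ let $\eta=\mathrm{e}^{-\tau/2}\to0$. On the ring let
$\eta=\mathrm{e}^{-\tau/2}=1/L$. In both cases, the expected time in $[0,\tau]$
during which $\eta_u$ is outside the range of Lemma~\ref{lem:crit} is
$O(\sqrt\tau)$.

By Markov's inequality, with probability at least $1-2\varepsilon-o(1)$ we have
$\gamma(z_u)\in[\delta,1-\delta]$ for at least half of the time. On that event
\eqref{eq:key} gives, with $c=\delta^2/3$ and up to probability $o(1)$,
\begin{equation}\label{eq:frac}
 \eta^{-c}\le Y(E_\ast+\ii\eta)\le\eta^{-1+c}.
\end{equation}
On $\mathbb{Z}$, the left inequality excludes an absolutely continuous part and the
right one excludes atoms, since $\varepsilon$ is arbitrary. This completes the proof
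of Thm.~\ref{thm:1}.

On the ring, drawing $(n,x)$ as in Thm.~\ref{thm:2} amounts to drawing $x$ uniformly
and $E_n=E_\ast$. The ratio $T=\eta\,Y(E_n+\ii\eta)/\varphi_n(x)^2$ is at least $1$.
By the semigroup property of the Poisson kernel and \eqref{eq:two},
\[
 \E\,T=\frac\eta L\,\E\sum_n\Tr\rho(E_n+\ii\eta)
 =\frac\eta{\pi L}\int\E\big(\Tr\rho(E+\ii\eta/2)\big)^2dE\le C .
\]
Together with \eqref{eq:frac} this proves the first assertion of Thm.~\ref{thm:2}.

It also shows that $0\le\E\log T\le C$. So \eqref{eq:key} yields, with
$\tau=2\log L$,
\begin{equation}\label{eq:D1}
 1-D_1(J)=\frac1\tau\int_0^\tau\E\big[\gamma(z_u)^2\,\big|\,E_\ast\in J\big]\,du+o(1).
\end{equation}
For $b\le1$, Lemma~\ref{lem:one} with $r=\lceil\sqrt b/\eta\rceil$ gives
$\E_{\Q_\eta}(1-\gamma^2)\le Cb^{1/6}$ for $1/L\le\eta\le\sqrt b/3$. Inserting this
in \eqref{eq:D1} with $J=\mathbb{R}$ completes the proof of Thm.~\ref{thm:2}.

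\section{Multifractality}\label{sect:multi}

Now $b$ is large, and constants are independent of $b$ and $q$ unless indicated.
Put $k=\lceil\log_2b\rceil$.

\subsection{The information dimension}

We iterate Lemma~\ref{lem:smooth} $k$ times. Let $|E|\le3E_0$, and define
\[
 z_0=E+\ii\eta,\qquad t_j=K\,\Im z_j,\qquad z_{j+1}=z_j+t_j\bar m(E),\qquad
 r_j=\lfloor c_1b/t_j\rfloor .
\]
At step $j$ we split off blocks with parameters $r_j$ and $t_j$. Here $K$ is a large
constant and $c_1$ a small one.

Assume $Cb/L\le\eta\le b^{-C}$. Then $b\le r_j\le L$ for $j\le k$, and the $r_j$
decrease geometrically. The total variance removed at distance $\ell$ is at most
\[
 \sum\nolimits_{j:\,2r_j\ge\ell}t_j/r_j\le Cc_1b/\max(\ell,b)^2\le s(\ell).
\]
So the splitting is possible, and we may take $t_\ast=1/b$. For the successive
models the lemma gives $\mathfrak{d}_j\le CK^{-2}\mathfrak{d}_{j+1}+C(K)/b$. Choose
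$K$ so that $CK^{-2}\le\frac12$. Since $\mathfrak{d}_k\le1/\lambda$, we conclude that
\[
 \mathfrak{d}_H(E+\ii\eta)\le C/b .
\]
Let $J'$ be the interval concentric with $J$ and three times as long. The
probability that $E_\ast\in J$ but $\Re z_u\notin J'$ is integrable in $u$. Also
$\P(E_\ast\in J)\ge c|J|$. So \eqref{eq:D1} gives the first bound of
Thm.~\ref{thm:3}.

\subsection{Revealing the potential}

For the second bound we fix a real energy $E$ and the matrix $H^0$, and reveal the
potential on growing intervals around $0$.

A site is called \emph{open} if its potential is $-\ii\lambda$, and \emph{closed} if
its potential is real. Site $0$ is closed from the start, with the dummy value
$V_0=0$. To close another site $y$, let $V_y$ perform a planar Brownian motion from
$-\ii\lambda$ until it hits the real axis. The final values are independent Cauchy
variables, as they should be.

From now on, with $\Gamma=-\Im V\ge0$,
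\[
 G=(H^0+V-E)^{-1},\qquad\rho=\Im G=G\Gamma\bar G,\qquad\psi=G\delta_0,\qquad
 Y=\rho_{00}=\sum\nolimits_y\Gamma_y|\psi_y|^2 .
\]
Almost surely all principal submatrices of the final matrix $H^0+V-E$ are
invertible, so $G$ exists at all times. It is a conformal local martingale, with
$dG=-\sum_yu_yu_y\tp\,dV_y$ and $u_y=G\delta_y$.

If every site is open or closed and $\Pi_o$ projects on the open ones, then
\begin{equation}\label{eq:open}
 \|\Pi_o\rho\Pi_o\|\le1/\lambda,\qquad|\Pi_o\psi|^2=Y/\lambda .
\end{equation}

\begin{lem}\label{lem:weak}
Let $\mathcal{N}\ge0$ be a real symmetric matrix. Suppose that $Y\le\hat Y$,
$\Tr\mathcal{N}\rho\le a$ and $\langle\psi,\mathcal{N}\psi\rangle\le a\hat Y$. After
closing any set of sites, and except with probability $C/T$ for $T\ge1$,
\[
 \Tr\mathcal{N}\rho\le Ta,\qquad\langle\psi,\mathcal{N}\psi\rangle\le4T^3a\hat Y .
\]
\end{lem}

\begin{proof}
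Stop when $Y$ reaches $T\hat Y$ or $\Tr\mathcal{N}\rho$ reaches $Ta$. Both are
non-negative local martingales, so stopping has probability at most $2/T$. Put
$\Phi=\mathcal{N}^{1/2}\psi$. Before stopping,
$|\Im\Phi|^2\le Y\,\Tr\mathcal{N}\rho\le T^2a\hat Y$. The real and imaginary parts of
$\Phi$ have the same quadratic variation. So the increment of the stopped $\Phi$ has
second moment at most $2T^2a\hat Y$. Apply Markov's inequality.
\end{proof}

\subsection{Admissible states}

For dyadic $R$, let $f_R(y)$ be $1-k^{-1}\log_2(|y|/2R)$ truncated to $[0,1]$. It
equals $1$ for $|y|\le2R$ and vanishes for $|y|\ge2^{k+1}R$. Put $B_R=[H^0,f_R]$, and
let $\Pi_r$ project on $[-r,r]$. We restrict to matrices $H^0$ such that, for all
dyadic $R\ge r\ge r_0$,
\begin{equation}\label{eq:good}
 \|B_R\|_2^2\le Cb/k,\qquad\|B_R\Pi_r\|_2^2\le Cb\,r/R,\qquad\|B_R\|\le\lambda/4 .
\end{equation}

This has probability at least $0.9$ if $r_0=r_0(b)$ is large. Indeed,
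$s(\ell)\le b/\ell^2$ gives the first two bounds in expectation. For the first, pass
to the variable $\log|y|$. Each entry of $B_R$ has variance at most $Cb/R^2$, so
Chebyshev's inequality gives failure probabilities $Ck/R^2$ and $C/(rR)$. The row
sums of the variances are at most $Cb/R$, so \eqref{eq:khin} gives
$\E\|B_R\|^4\le Cb^2/R$. All these bounds are summable.

Let the closed set be $I\subset[-r,r]$, with projector $\Pi_I$ and $r\ge r_0$
dyadic. Define
\[
 \mathcal{N}_{I,r}=\sum_{R\ge r\ \mathrm{dyadic}}(R/r)^{1/2}\;
 \Pi_I\big(B_R\tp B_R+R^{-1}\big)\Pi_I .
\]
For $r'\ge r$ we have
\begin{equation}\label{eq:contract}
 \mathcal{N}_{I,r'}\le(r/r')^{1/2}\mathcal{N}_{I,r}.
\end{equation}
Call the state, together with $r$ and a number $\hat Y$, \emph{admissible} if
\begin{equation}\label{eq:adm}
 Y\le\hat Y,\qquad\Tr\mathcal{N}_{I,r}\,\rho\le1,\qquad
 \langle\psi,\mathcal{N}_{I,r}\psi\rangle\le\lambda\hat Y/32 .
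\end{equation}
These conditions say that the closed region neither conducts well nor sends the wave
$\psi$ far away.

Initially $I=\{0\}$. The entry $H^0_{00}$ has a bounded density and is independent of
the other entries, so $|G_{00}|\le C(b)$ with probability at least $0.9$. On this
event and \eqref{eq:good}, the initial state is admissible with some $r$ and $\hat Y$
depending only on $b$ and $\lambda$.

\subsection{One step}

Let $p=q-1$ and $y_\ast=1-1/2q$. Define $\phi(y)=y^{-p}$ for $y\ge y_\ast$, and
continue $\phi$ by its tangent line for $0\le y\le y_\ast$. Then $\phi$ is convex and
decreasing, and
\[
 \phi(y)\le y^{-p},\qquad\phi\le Cq,\qquad\phi^{-1/p}\ge1/2\mathrm{e} .
\]

Start from an admissible state with $r\le\sqrt L$. Close all the sites of
$I'=[-r_1,r_1]$, where $r_1=2^{k+1}r$. Write $Y'$ for the new value of $Y$, and put
\[
 y=Y'/\hat Y,\qquad\hat Y'=\hat Y\,\phi(y)^{-1/p}\ge Y' .
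\]
Let $r'\ge r_1$ be the smallest dyadic number that makes the new state admissible.

\begin{lem}\label{lem:step}
For $1<q\le b^{1/3}$ and $T\ge1$,
\[
 \E\,\phi(y)\ge1+c\,pq\,k/b,\qquad\P\big(r'/r>b^CT^6\big)\le C/T .
\]
\end{lem}

\begin{proof}
We begin with the second bound. Let $\mathcal{N}=\mathcal{N}_{I',r_1}$. By
\eqref{eq:good}, $\Tr\mathcal{N}\le Cb$. Split vectors into their closed and open
parts, and use \eqref{eq:open}, \eqref{eq:contract} and \eqref{eq:adm}. This shows
that before the step $\Tr\mathcal{N}\rho\le Cb$ and
$\langle\psi,\mathcal{N}\psi\rangle\le Cb\hat Y$. Now apply Lemma~\ref{lem:weak},
\eqref{eq:contract}, and $\hat Y'\ge\hat Y/2\mathrm{e}$.

For the first bound, write $y_\tau=Y_\tau/\hat Y$ during the step. This is a
non-negative local martingale. Note that $q^2k\le b$. If $y_0\le1-1/4q$, Jensen's
inequality gives $\E\phi(y)\ge\phi(y_0)\ge1+p/4q$, which suffices.

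Otherwise let $\tau$ be the first time at which $|y_\tau-1|=1/2q$, or the end of the
step if that comes first. In this range $\phi''\ge c\,pq$, so
\begin{equation}\label{eq:convex}
 \E\,\phi(y)\ge\E\,\phi(y_\tau)\ge1+c\,pq\,\E(y_\tau-y_0)^2 .
\end{equation}
If early stopping has probability at least $1/12$, then
$\E(y_\tau-y_0)^2\ge c/q^2$ and we are done. Assume it has probability less than
$1/12$.

Put $f=f_r$ and $B=B_r$, and let $j$ be as in \eqref{eq:neg}. We follow the weighted
flux $Z$ and the conductance $\mathcal{C}$,
\[
 Z=\sum\nolimits_yf(y)\,\Gamma_y|\psi_y|^2\in[0,Y],\qquad
 \mathcal{C}=\Tr\rho B\rho B\tp .
\]
Pair the equation $(H^0+V-E)\psi=\delta_0$ with $f\psi$ and take imaginary parts.
This gives current conservation, $Y-Z=j(\psi)$. By It\^o's formula and
\eqref{eq:neg}, with sums over the sites still in motion, the rates are as follows:
\[
 \text{drift of }j(\psi)=2\sum|\psi_y|^2j(u_y),\qquad
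 \text{drift of }\mathcal{C}=-4\sum j(u_y)^2,
\]
\[
 \text{quadratic variation of }Y=\sum|\psi_y|^4 .
\]
Up to time $\tau$, both $Y$ and $j(\psi)$ are bounded, and $\mathcal{C}\ge0$. The
Cauchy-Schwarz inequality therefore gives
\begin{equation}\label{eq:nash}
 Z_0-\E\,Z_\tau=\E\,j(\psi_\tau)-j(\psi_0)
 \le\big(\mathcal{C}_0\;\E(Y_\tau-Y_0)^2\big)^{1/2}.
\end{equation}
It remains to estimate $\mathcal{C}_0$, $Z_0$ and $\E Z_\tau$.

Since $f=1$ on $I$, we have $\Pi_IB\Pi_I=0$. By \eqref{eq:open}, \eqref{eq:good} and
\eqref{eq:adm},
\[
 \mathcal{C}_0^{1/2}=\|\rho^{1/2}B\rho^{1/2}\|_2
 \le\lambda^{-1}\|B\|_2+2\lambda^{-1/2}\|B\Pi_I\rho^{1/2}\|_2\le C\sqrt{b/k}\;.
\]

Initially the vector $(1-f)\psi$ lives on open sites, and $H^0+V-E$ maps it to
$-B\psi$. Hence $\lambda|(1-f)\psi|\le|B\psi|$. Using $\hat Y\le\frac43Y_0$,
\[
 Y_0-Z_0\le|B\psi|\sqrt{Y_0/\lambda}
 \le\Big(\sqrt{\lambda\hat Y/32}+\|B\|\sqrt{Y_0/\lambda}\Big)\sqrt{Y_0/\lambda}
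 \le Y_0/2 .
\]
So $Z_0\ge3\hat Y/8$.

At the end of the step the support of $f$ is closed, so $Z=0$. At an early stop
$Z\le3\hat Y/2$. Thus $\E Z_\tau\le\hat Y/8$.

Now \eqref{eq:nash} gives $\E(y_\tau-y_0)^2\ge ck/b$, and \eqref{eq:convex} finishes
the proof.
\end{proof}

\subsection{Iteration and return to eigenvectors}

The tail bound of Lemma~\ref{lem:step} and $\phi\le Cq$ give
$\E[\phi\log(r'/r)]\le Ck\,\E\phi$. Put $\theta=c'pq/b$, with $c'$ small. Then
\[
 \E\big[\phi\,(r/r')^\theta\big]\ge(1-C\theta k)\,\E\phi\ge1+c\,pq\,k/2b .
\]
For $r\le\sqrt L$, the probability of $r'>L$ tends to zero uniformly as
$L\to\infty$. So for large $L$,
\begin{equation}\label{eq:sub}
 \E\big[\hat Y'^{-p}\,r'^{-\theta};\ r'\le L\big]\ge\hat Y^{-p}\,r^{-\theta}.
\end{equation}

Let $\psi_\infty$ be the value of $\psi$ when all sites are closed. We claim that
from every admissible state with $r\le L$,
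\begin{equation}\label{eq:value}
 \E\,|\psi_\infty|^{-2p}\ge c(q)\,\hat Y^{-p}L^{-p}\,(\sqrt L/r)^\theta .
\end{equation}
Indeed, \eqref{eq:open} and \eqref{eq:adm} imply $\Tr\rho\le CL$ and
$|\psi|^2\le CL\hat Y$. Lemma~\ref{lem:weak} with $\mathcal{N}=\mathrm{Id}$ then gives
$|\psi_\infty|^2\le CL\hat Y$ with probability at least $1/2$. This proves
\eqref{eq:value} for $r\ge\sqrt L$. Smaller $r$ follow from \eqref{eq:sub} by downward
induction.

Let $\mathcal{S}$ be the event $\max_x\sum_y|H^0_{xy}|\le(\log L)^2$. It is translation
invariant, and its probability tends to one. Applying \eqref{eq:value} to the initial
state, we get for every $E$
\begin{equation}\label{eq:neg-moment}
 \E\big[|\psi_\infty|^{-2p};\mathcal{S}\big]\ge c(b,q)\,L^{-p+\theta/2}.
\end{equation}

We now restore the true potential at site $0$. The energy $E$ is an eigenvalue exactly
when $V_0=-1/\psi_\infty(0)$. The eigenvector is then $\psi_\infty/|\psi_\infty|$, so
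that $V_0^2\varphi_n(0)^2=|\psi_\infty|^{-2}$. Also
$\partial E_n/\partial V_0=\varphi_n(0)^2$. Changing variables from $V_0$ to $E$ in the
Cauchy integral gives
\[
 \E\Big[\sum_{E_n\in J}\big((\lambda^2+V_0^2)\,\varphi_n(0)^2\big)^q;\mathcal{S}\Big]
 \ge\frac\lambda\pi\int_J\E\big[|\psi_\infty|^{-2p};\mathcal{S}\big]\,dE .
\]
The same holds at every site. On $\mathcal{S}$, the matrix $H^0$ has norm at most
$(\log L)^2$ on $\ell^{2q}$. The eigenvalue equation $V\varphi_n=(E_n-H^0)\varphi_n$
therefore removes the factors $\lambda^2+V_x^2$ at the cost of a power of $\log L$.

Finally $\E\,\#\{n:E_n\in J\}\le L|J|/\pi\lambda$. Summing over the $L$ sites and using
\eqref{eq:neg-moment}, we arrive at
\[
 \Big\langle\sum\nolimits_x|\varphi_n(x)|^{2q}\Big\rangle_J\ge L^{-p+\theta/2-o(1)} .
\]
Hence $\limsup D_q(J)\le1-\theta/2p=1-c'q/2b$. This completes the proof of
Thm.~\ref{thm:3}.

\end{document}
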